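\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\lk}{lk}

\title[$n$-fold branched coverings of $S^n$]{Manifolds and Witt spaces as $n$-fold branched coverings of $S^n$, and spheres in symmetric products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected oriented PL manifold of dimension $n$ is an $n$-fold branched covering of $S^n$. The number of sheets is optimal in every dimension. This extends the theorems of Hilden, Hirsch and Montesinos for $n=3$ and of Piergallini for $n=4$. The result holds for all closed connected oriented normal pseudomanifolds, in particular for normal Witt spaces and normal complex projective varieties. The proof lowers the degree of a covering by cutting a family of directed graphs along colored transversal discs. As applications, every such space $X$ is $W/S_{n-1}$ for an $S_n$-invariant polyhedron $W\subset X^n$ with $W/S_n\cong S^n$, and the signature of a normal Witt space is a twisted signature of the sphere with coefficients of rank $n-1$.
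\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W$ be a compact polyhedron with an action of a finite group $G$, and let $H\subset G$ have index $d$. The projection $W/H\to W/G$ is a $d$-fold ramified covering in the sense of Smith \cite{Sm}: its fibers, counted with multiplicities, vary continuously in the $d$-th symmetric product of $W/H$. Conversely, every $d$-fold ramified covering has this form with $G=S_d$ and $H=S_{d-1}$ \cite{Do}.

Such presentations are a basic tool for computing signatures and $L$-classes. Hirzebruch \cite{Hz} and Zagier \cite{Z} used them for manifolds, and Banagl \cite{B} for Witt pseudomanifolds. Aligholi \cite{A} recently obtained the $L$-classes of the symmetric products $X^{(d)}=X^d/S_d$ of a Witt space from the action of $S_d$ on $X^d$. This paper concerns the existence question behind the method: how large must $d$ be in order to present a given space over a sphere?

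Alexander \cite{Al} showed in 1920 that every closed oriented PL $n$-manifold is a branched covering of $S^n$. The degree of his covering grows with the number of simplices. Berstein and Edmonds \cite{BE1} proved that the degree is at least the rational cup length, so the torus $T^n$ needs at least $n$ sheets. It is a long-standing problem whether $n$ sheets always suffice. This is classical for $n=2$. It was proved for $n=3$ by Hilden \cite{Hi}, Hirsch \cite{Hs} and Montesinos \cite{M1}, and for $n=4$ by Piergallini \cite{P}. For $n\ge5$ we know of no earlier bound depending only on $n$.

We solve the problem in all dimensions, and we allow singularities.

\begin{theorem}\label{main}
Let $X$ be a closed connected oriented normal PL pseudomanifold of dimension $n\ge2$, for example a closed connected oriented smooth or PL manifold. Then for every $d\ge n$ there is a simple PL branched covering $X\to S^n$ of degree $d$.
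\end{theorem}

Here \emph{normal} means that simplices of codimension at least two have connected links. It cannot be dropped, since a wedge of $r$ spheres needs $r$ sheets. \emph{Simple} means that the monodromy around each codimension two simplex of the branch set is a transposition. The branch set is a subpolyhedron of codimension two; we do not claim that it is a submanifold.

The proofs in dimensions three and four rest on Heegaard splittings, surgery presentations and covering moves. Our approach is an induction over links, in which we control the local degree $e_f(x)$ of a covering $f$ along with its total degree. We call a branched covering in dimension $n$ \emph{mild} if
\begin{equation}\label{mild}
\dim\{x: e_f(x)\ge j\}\le n-j\qquad\text{for all }j\ge2,
\end{equation}
where a set of negative dimension is empty. The main step shows that a mild covering can shed its superfluous sheets, and can do so through a mild cobordism.

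\begin{theorem}\label{reduction}
Let $L$ be a closed connected oriented normal pseudomanifold of dimension $k\ge1$, and let $g:L\to S^k$ be a mild branched covering of degree $N>k$. Let $V$ be $L\times I$ with the interiors of $N-k$ disjoint balls deleted from its manifold part. Then there is a mild branched covering $V\to S^k\times I$ such that
\begin{enumerate}
\item over $S^k\times0$ it is $g:L\times 0\to S^k\times 0$;
\item $L\times1\to S^k\times1$ is mild of degree $k$, and the boundary of each deleted ball maps homeomorphically onto $S^k\times1$.
\end{enumerate}
\end{theorem}

Applied to the links in Alexander's covering, the cobordism lowers the local degrees and gives the following.

\begin{theorem}\label{existence}
Every closed oriented normal pseudomanifold of dimension $n\ge2$ admits a mild branched covering of $S^n$.
\end{theorem}

One more application of Theorem \ref{reduction}, to $X$ itself, then gives Theorem \ref{main}.

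To prove Theorem \ref{reduction}, we add $1$-handles to $L$ and map the result onto a $(k-1)$-dimensional polyhedron $Z\subset S^k$, with directed graphs as fibers. Mildness and general position imply that the fiber $\Gamma_\tau$ over an open simplex $\tau$ of $Z$ satisfies
\begin{equation}\label{count}
\dim\tau+b_1(\Gamma_\tau)\le k.
\end{equation}
This is exactly what is needed to cut all directed cycles by transversal discs of $k$ colors, where discs of one color have disjoint images. Each color then accounts for one sheet of the new covering.

Several ingredients have precedents. Putting the space of components of one-dimensional fibers in general position is an idea of Gromov \cite{Gr}, who used it to obtain maps $M^n\to\R^n$ of bounded multiplicity. Exchanging a ball for its complement in the sphere is Alexander's device \cite{Al}. Our coloring lemma is in the spirit of Ostrand's theorem \cite{O}. The surgery which removes auxiliary handles is due to Montesinos \cite{M2} and Edmonds \cite{E}; we include a proof in order to keep track of \eqref{mild}.

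Finally, we give two applications to the objects studied in \cite{A,B}. The first concerns Cartesian powers and symmetric products.

\begin{corollary}\label{symmetric}
Let $X$ be as in Theorem \ref{main}. There is an embedding $S^n\hookrightarrow X^{(n)}$ whose preimage $W\subset X^n$ satisfies $W/S_n\cong S^n$ and $W/S_{n-1}\cong X$.
\end{corollary}

The second concerns the degree zero $L$-class of a Witt space \cite{Si}. Intersection homology is taken with lower middle perversity and real coefficients.

\begin{corollary}\label{witt}
Let $X$ be as in Theorem \ref{main}, and assume that $X$ is a Witt space. There is an orthogonal local system $\cV$ of rank $n-1$ on the complement of a codimension two subpolyhedron of $S^n$, with monodromy in the reflection representation of $S_n$, whose intersection complex is self-dual and for which
\[
IH_*(X)\cong H_*(S^n)\oplus IH_*(S^n;\cV).
\]
If $4$ divides $n$, then $\sigma(X)=\sigma(S^n;\cV)$.
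\end{corollary}

\section{Background}

Notation:
\begin{enumerate}
\item Spaces are polyhedra, maps are PL, and $I=[0,1]$. We write $K'$ for the barycentric subdivision of $K$, $\hat\sigma$ for the barycenter of $\sigma$, and $A\searrow A_0$ for a collapse. We use the standard facts on triangulating maps, regular neighborhoods and handle cancellation from \cite{RS}.
\item From now on \emph{pseudomanifold} means compact oriented normal pseudomanifold, possibly with collared boundary. Such a space is a manifold outside a subset of codimension three. If it is connected, no subpolyhedron of codimension two disconnects it. In a closed pseudomanifold, the link of a simplex of codimension at least two is a closed connected pseudomanifold.
\end{enumerate}

\subsection{Branched coverings}

Let $X$ be an $n$-dimensional pseudomanifold and $Q$ a compact connected oriented $n$-manifold. A map $f:X\to Q$ with $f^{-1}(\partial Q)=\partial X$ is a \emph{branched covering} if it embeds each $n$-simplex of some triangulation of $X$, preserving the orientation.

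Make $f$ simplicial. Two $n$-simplices with a common $(n-1)$-face go to opposite sides of its image. Hence $f$ is an ordinary covering over the complement of the $(n-2)$-skeleton, and its number of sheets is the \emph{degree}. The same applies to the induced maps of links. Thus $f$ is open and finite-to-one, and a generic point near $f(x)$ has a well-defined number $e_f(x)\ge1$ of preimages near $x$. These local degrees add up to the degree on each fiber, and $e_f(x)=1$ exactly when $f$ is a local homeomorphism at $x$. We put $\Ram f=\{e_f\ge2\}$. Its image is the \emph{branch set}.

The following properties of condition \eqref{mild} will be used.
\begin{enumerate}
\item[(M1)] Suppose $Q$ is a finite union of codimension zero submanifolds $Q_i$, and each $f^{-1}(Q_i)\to Q_i$ is a mild branched covering. Then $f$ is mild, because $e_f(x)$ can be computed over any $Q_i$ containing $f(x)$.
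\item[(M2)] If $f$ is mild, so is $f\times\mathrm{id}_I$. If $f:X\to S^n$ is mild of degree at most $n+1$, then its cone $cX\to D^{n+1}$ is mild.
\item[(M3)] Let $f:X\to S^n$ be mild, $n\ge2$. Slit one sheet along a small $(n-1)$-disc away from the branch set, and glue in crosswise a copy of $S^n$ slit along the same disc. This gives a mild covering of $S^n$ by $X\#S^n\cong X$ with one more sheet.
\end{enumerate}
Two mild coverings $L\to S^k$ are \emph{concordant} if they are the ends of a mild covering $L\times I\to S^k\times I$.

\subsection{General position}\label{perturb}

Let $Q$ be $S^n$ or $S^{n-1}\times I$. In the first case let $U\subset Q$ be a ball with the branch set in its interior, and in the second let $U=Q$. Identify $U$ with a polyhedral region in $\R^n$. Triangulate $X$ so that $f^{-1}(U)$ is a subcomplex on whose simplices $f$ is linear. A \emph{perturbation} of $f$ moves slightly the images of the interior vertices of $f^{-1}(U)$.

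A perturbation is a branched covering with the same function $e_f$. Indeed, the local degree on an open simplex is a normalized sum of solid angles, hence an integer depending continuously on the images of the vertices. If $X$ is closed, apply this remark to $f\times\mathrm{id}_I$, with $X\times I$ triangulated without new vertices. It shows that a mild covering is concordant to its perturbations.

Simplices with common vertices need some care in general position arguments. One subdivision is enough.

\begin{lemma}\label{gp}
Let $\sigma_1,\dots,\sigma_r$ be distinct open simplices of a finite complex $K$, and let $u:|K|\to\R^m$ be linear on the simplices of $K'$. Keep the values of $u$ at the vertices other than the $\hat\sigma_i$ fixed. For almost all values $u(\hat\sigma_1),\dots,u(\hat\sigma_r)$,
\[
\dim\bigcap_i u(\sigma_i)\le m-\sum_i(m-\dim\sigma_i).
\]
\end{lemma}

\begin{proof}
For $x_i\in\sigma_i$, the point $u(x_i)$ is a convex combination of $u(\hat\sigma_i)$, with positive coefficient, and of values at barycenters of proper faces of $\sigma_i$. So for fixed $(x_i)$ the map $(u(\hat\sigma_i))_i\mapsto(u(x_i))_i$ is a triangular affine isomorphism. The equations $u(x_1)=\dots=u(x_r)$ therefore define a semialgebraic set of codimension $(r-1)m$ in the space of points and parameters. Its fiber over almost every parameter has dimension at most $\sum\dim\sigma_i-(r-1)m$.
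\end{proof}

Taking $m=n$ and $r=2$, we see that every mild covering of $Q$ has a perturbation which is simple.

\subsection{Surgery on circles}

\begin{lemma}[cf.\ \cite{E,M2}]\label{arc}
Let $f:X\to Q$ be a simple branched covering of degree $d\ge3$ in dimension $n\ge3$, with $X$ connected and $Q$ simply connected. Let $K$ be an embedded circle in the interior of the manifold part of $X$. There is an arc $\alpha\subset Q$, meeting the branch set only in its endpoints, which lie in open $(n-2)$-simplices, such that $f^{-1}(\alpha)$ consists of $d-2$ arcs and a circle $K_\alpha$ isotopic to $K$.
\end{lemma}

\begin{proof}
Make $f$ simplicial. Let $Q^*$ be the interior of $Q$ minus the $(n-3)$-skeleton, and put $X^*=f^{-1}(Q^*)$. Then $Q^*$ is simply connected, $X^*$ is a connected manifold, and we may assume $K\subset X^*$. Fix $y\in Q^*$ off the branch set, with preimages $x_1,\dots,x_d$.

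A \emph{lasso} is a path in $Q^*$ from $y$ which meets the branch set only at its other end. Exactly two of its lifts end at a common point. Together they form a path between two distinct points $x_i,x_j$. Let $\cS_{ij}$ be the set of homotopy classes of paths in $X^*$ from $x_i$ to $x_j$ obtained in this way.

The meridian loop of a lasso lifts to this path, its inverse, and $d-2$ null-homotopic loops. Hence, preceding one lasso by the meridian of another, we get
\begin{equation}\label{compose}
\cS_{ij}\,\cS_{jl}\subset\cS_{il}\qquad\text{for distinct }i,j,l.
\end{equation}
Meridians generate the fundamental group of the complement of the branch set in $Q^*$. So every class of paths between points of $f^{-1}(y)$ is a product of elements of the sets $\cS_{ij}$. By connectedness and \eqref{compose}, all $\cS_{ij}$ with $i\ne j$ are nonempty. We also have
\begin{equation}\label{compose3}
\cS_{ij}\,\cS_{ji}\,\cS_{il}\subset\cS_{il}.
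\end{equation}
For $l\ne j$ this is \eqref{compose} applied twice. For $l=j$, choose a third index $m$ and $c\in\cS_{jm}$, multiply on the right by $c$, use the previous case, and multiply by $c^{-1}$. By \eqref{compose} and \eqref{compose3}, any product with distinct endpoints reduces to a single factor. Thus $\cS_{12}$ contains all classes of paths from $x_1$ to $x_2$.

Write the class of $K$ as $ab^{-1}$ with $a,b\in\cS_{12}$. The two lassos, put in general position, form an arc $\alpha$ with $K_\alpha$ homotopic to $K$. If $n\ge4$, homotopic circles are isotopic and we are done.

If $n=3$, it remains to realize crossing changes of $K_\alpha$. A crossing change pushes a finger along an arc $\lambda$ from $K_\alpha$ to itself and makes a clasp at the end. By general position, $f(\lambda)$ is an embedded arc which avoids the branch set and meets $\alpha$ only in its endpoints. Make the corresponding finger and clasp on $\alpha$. Then $K_\alpha$ acquires the desired clasp, and a second finger along another lift $\lambda'$ of $f(\lambda)$. The second finger can be withdrawn by an isotopy unless $\lambda'$ ends on $K_\alpha$.

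In that case, first splice into $f(\lambda)$ a thin meridian loop which exchanges the sheet of $\lambda'$ with a third sheet, different from that of $\lambda$. It exists because all $\cS_{ij}$ are nonempty. This changes $\lambda$ by an isotopy in the complement of $K_\alpha$, and the new $\lambda'$ does not end on $K_\alpha$.
\end{proof}

\begin{corollary}\label{surgery}
Let $f:X\to Q$ be mild of degree $d\ge3$, where $X$ is connected, $Q$ is $S^n$ or $S^{n-1}\times I$, and $n\ge3$.
\begin{enumerate}
\item Let $Q=S^n$ and let $K$ be a circle in the manifold part of $X$. For some framing of $K$, the map $f$ extends to a mild covering
\[
(X\times I)\cup(\text{$2$-handle along }K\times1)\longrightarrow S^n\times I
\]
whose other end is mild.
\item If $X\cong X_0\#(S^1\times S^{n-1})$, there is a mild covering $X_0\to Q$ of degree $d$ which agrees with $f$ on the boundary.
\end{enumerate}
\end{corollary}

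\begin{proof}
Perturb $f$ to be simple, and let $U$ be a regular neighborhood of the arc in Lemma \ref{arc}. Its preimage consists of $d-2$ balls and a neighborhood $S^1\times D^{n-1}$ of $K_\alpha$. The latter is the double covering of $U$ branched along two trivial discs. Its deck transformation reflects both factors, and extends to $D^2\times D^{n-1}$. The quotient of $D^2\times D^{n-1}$ is an $(n+1)$-ball having $U$ as a face.

For (1), attach this ball to $S^n\times I$ along $U\times1$. Upstairs attach $D^2\times D^{n-1}$ and $d-2$ copies of the ball. All new ramification has local degree two and codimension two.

For (2), take $K=S^1\times\mathrm{pt}$, and replace the double covering $S^1\times D^{n-1}\to U$ by the double covering of a ball by $D^2\times S^{n-2}$. Surgery on this circle removes the summand, whatever the framing.
\end{proof}

\section{Slits and colorings}

\subsection{The covering associated with a system of slits}\label{slits}

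Let $(B,Q)$ be $(S^{k-1},S^k)$ or $(S^{k-1}\times I,S^k\times I)$. Identifying $S^{k-1}\times\R$ with the complement of two poles in $S^k$, we regard $B\times\R$ as an open subset of $Q$. Let
\[
G=(\pi,\theta):Y\longrightarrow B\times S^1
\]
be a mild branched covering such that each fiber of $\pi$ contains only finitely many points of $\Ram G$. These fibers are graphs, directed by increasing $\theta$. A point $x$ has $e_G(x)$ incoming and $e_G(x)$ outgoing edges.

A \emph{plaque} is a subset of $Y\setminus\Ram G$ which $\pi$ maps PL homeomorphically onto an open subset of $B$. A \emph{slit} is a compact codimension zero submanifold $D$ of a plaque, meeting the boundary regularly. Its \emph{rim} is its frontier in the plaque.

Given finitely many disjoint slits, let $Y^{cut}$ be $Y$ cut open along them. Each slit is replaced by two banks, joined along the rim. The fibers arrive at one bank and depart from the other. For a function $h$ on $Y^{cut}$, we denote its restrictions to these banks by $h^{in}$ and $h^{out}$, respectively.

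\begin{definition}
A \emph{height function} is a PL function $h:Y^{cut}\to\R$ which increases strictly along the fibers of $\pi$, and satisfies $h^{in}>h^{out}$ away from the rims. The \emph{lens} of a slit $D$ is
\[
\Lambda(D)=\{(\pi(x),y): x\in D,\ h^{out}(x)\le y\le h^{in}(x)\}\subset Q.
\]
\end{definition}

Suppose each slit has one of the colors $1,\dots,N$, and lenses of the same color are disjoint. Let $Q_c$ be the closure of the complement in $Q$ of the lenses of color $c$. Form
\begin{equation}\label{assembly}
\widehat Y=Y^{cut}\cup Q_1\cup\dots\cup Q_N
\end{equation}
from the disjoint union, by gluing the banks of each slit to the top and bottom of its lens through $(\pi,h)$.

\begin{lemma}\label{cover}
The map $\widehat Y\to Q$, given by $(\pi,h)$ on $Y^{cut}$ and by the inclusion on each $Q_c$, is a mild branched covering of degree $N$.
\end{lemma}

\begin{proof}
Both $h$ and $\theta$ increase along the fibers. Hence $(\pi,h)$, like $(\pi,\theta)$, embeds the top simplices of a suitable triangulation and preserves their orientation. At an arriving bank, $Y^{cut}$ lies below the top of the lens and $Q_c$ lies above it. At a departing bank, $Y^{cut}$ lies above the bottom of the lens and $Q_c$ lies below it. So the map is a local homeomorphism along the banks, away from the rims.

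Near a point of a rim, $Y^{cut}$ covers the lens twice and its complement once, while $Q_c$ covers the complement once. This is the standard double branching along the rim, which has codimension two.

Near a point $x$ outside the slits, a generic fiber consists of $e_G(x)$ arcs, and $h$ is injective on each. So the local degree at $x$ is at most $e_G(x)$. This proves \eqref{mild}. A point near a pole has one preimage in each $Q_c$ and no others, so the degree is $N$.
\end{proof}

\begin{lemma}\label{height}
\begin{enumerate}
\item A height function exists if every directed cycle in a fiber of $\pi$ meets a slit away from its rim.
\item For $B=S^{k-1}$, any two height functions $h_0,h_1$ for the same slits are the ends of a height function on $Y\times I$ for the product slits.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $\pi:Y^{cut}\to B$ simplicial, with the banks as subcomplexes and the rims as full subcomplexes. Call an edge \emph{vertical} if $\pi$ collapses it. The fibers are one-dimensional, so a simplex has at most one vertical edge, and the fibers in that simplex are parallel to it. Hence a function which is linear on simplices is a height function as soon as it increases along the vertical edges and satisfies $h^{in}>h^{out}$ at the vertices off the rims.

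In (1), the fiber of $Y^{cut}$ over a vertex of $B$ has no directed cycle. So we can assign values in $[0,1]$ to its vertices, increasing along the edges, with all sources at $0$ and all sinks at $1$. Vertices of departing banks off the rims are sources, and those of arriving banks are sinks.

In (2), triangulate $Y^{cut}\times I$ in the same way, with $h_0,h_1$ linear on the simplices of the ends. Give a vertex $(x,t)$ the value $(1-t)h_0(x)+th_1(x)$.
\end{proof}

\subsection{A coloring lemma}

Let $\Gamma$ be a finite directed graph. Let $\cC$ be a set of simple directed cycles in $\Gamma$, and let $\rho(\cC)$ be the dimension of their span in $H_1(\Gamma;\R)$. For each of $d$ colors, fix a finite set of \emph{labels}. A label is a point of $\Gamma$ with one incoming and one outgoing direction. We assume that every cycle in $\cC$ contains a label of every color.

Let $\cC_p\subset\cC$ consist of the cycles which avoid the label $p$. The multiplicity at $p$ is a linear functional on $H_1(\Gamma;\R)$. Therefore
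\begin{equation}\label{drop}
\rho(\cC_p)\le\rho(\cC)-1\quad\text{if $p$ lies on a cycle in }\cC.
\end{equation}

A \emph{system} on a compact polyhedron $A$ is a finite family of compact subpolyhedra, called \emph{pieces}. Each piece has a color and a label of that color, and pieces of the same color are disjoint. The system \emph{blocks} $\cC$ if, for all $a\in A$ and $\gamma\in\cC$, some piece containing $a$ has its label on $\gamma$.

An \emph{extension} to $A$ of a system on a subpolyhedron $A_0$ is a system obtained as follows. Each piece $C$ is enlarged to a piece $C^+$ with the same color and label, such that $C^+\cap A_0=C$ and $C^+\searrow C$. In addition, new collapsible pieces disjoint from $A_0$ may be added. An extension of an extension is an extension. Moreover, if $A=A_0\cup A_1$, an extension from $A_0\cap A_1$ to $A_1$ gives an extension from $A_0$ to $A$.

\begin{lemma}\label{coloring}
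Suppose that $\cC=\emptyset$ or $\dim(A\setminus A_0)+\rho(\cC)\le d$. Then every system on $A_0$ which blocks $\cC$ has an extension to $A$ which blocks $\cC$.
\end{lemma}

\begin{proof}
We use induction on $d$. There is nothing to prove if $\cC=\emptyset$ or $A=A_0$, and this covers $d=0$. Adding one simplex at a time, we may assume that $A$ is an $m$-ball, that $A_0=E$ is its boundary, and that $m+\rho(\cC)\le d$. Write
\[
A=(E\times[0,2])\cup A_1,
\]
where $E=E\times0$ and $A_1$ is a ball with boundary $E\times2$. If $m=0$, then $E$ is empty. We first free the color $d$ in the collar, and then use it on all of $A_1$.

Let $C_1,\dots,C_r$ be those pieces of color $d$ whose labels $p_1,\dots,p_r$ lie on some cycle in $\cC$. The other pieces of color $d$ will not be enlarged. Let $E_0$ be the closure of $E\setminus\bigcup C_i$. Blocking is a closed condition, so the colors less than $d$ block $\cC$ on $E_0$. Extend their pieces as products over $E_0\times[0,1]$. Since $(m-1)+\rho(\cC)\le d-1$, the induction hypothesis extends them from $E_0\times1$ to $E\times1$, still blocking $\cC$. These colors are now defined on
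\[
T=(E\times\{0,1\})\cup(E_0\times[0,1]).
\]

They block $\cC_{p_i}$ on $T\cap(C_i\times[0,1])$. Indeed, on $C_i\times0$ the only label of color $d$ is $p_i$, and on the rest of this set they block all of $\cC$. By \eqref{drop} and the induction hypothesis, they extend over $C_i\times[0,1]$ so as to block $\cC_{p_i}$. Enlarge $C_i$ to $C_i\times[0,1]$. The resulting system blocks $\cC$ on $E\times[0,1]$.

Over $E\times[1,2]$, extend only the colors less than $d$, as products. They block $\cC$ there. Finally, make $A_1$ a new piece of color $d$, with a label $p$ lying on a cycle in $\cC$. By \eqref{drop} and the induction hypothesis, the other colors extend over $A_1$ so as to block $\cC_p$.
\end{proof}

\section{Reduction of the degree}

This section contains the proof of Theorem \ref{reduction}. By (M1), we may replace $g$ by a concordant covering whenever convenient.

\subsection{Circles and surfaces}

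For $k=1$, extend $g$ to a covering $D^2\to D^2$ with $N-1$ points of local degree two, and delete the preimage of a small open disc off the branch set.

For $k=2$, perturb $g$ to be simple. By the theorem of L\"uroth, Clebsch and Hurwitz, any two simple coverings of $S^2$ by the same connected surface and of the same degree are equivalent \cite{BE2}. So we may assume that $g$ is obtained from a double covering by applying (M3) $N-2$ times. Shrink these $N-2$ slits until they disappear. The trace is the required covering of $S^2\times I$.

For the rest of the section $k\ge3$ and $B=S^{k-1}$.

\subsection{A map with small fibers}

Choose the identification $B\times\R\subset S^k$ so that the branch set of $g$ lies in the interior of a cube in $B\times(0,1)$, on which the projection to $B$ is linear. Then $g^{-1}(B\times[0,1])$ has $N$ boundary spheres over $B\times0$ and $N$ over $B\times1$. Glue them in pairs by the identity of $B$. We obtain a closed connected pseudomanifold $Y$ and a mild covering
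\[
G=(\pi,\theta):Y\to B\times S^1.
\]
Denote the glued spheres by $\Sigma_1,\dots,\Sigma_N$. They are plaques. If we take $\Sigma_c$ as the only slit of color $c$, and the coordinate in $[0,1]$ as height function, then \eqref{assembly} gives back $g:L\to S^k$.

Perturb $g$ over the cube so that $\pi$ is injective on each simplex of $\Ram G$. This is possible because $\dim\Ram G\le k-2$. Now subdivide barycentrically and perturb again, so slightly that injectivity persists, and so that Lemma \ref{gp} holds for $\pi$ and all sets of the original open simplices of $\Ram G$. We are then in the setting of Section \ref{slits}.

Subdivide further to make $\pi$ simplicial, and let $\beta$ be an open simplex of $B$. The ramified points over $b\in\beta$ lie in distinct original open simplices $\sigma_i$, which do not depend on $b$. On $\sigma_i$, mildness gives $e_G-1\le k-1-\dim\sigma_i$. Hence Lemma \ref{gp} gives
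\begin{equation}\label{ramcount}
\sum_{x\in\pi^{-1}(b)}(e_G(x)-1)\le k-1-\dim\beta.
\end{equation}

Next we separate the components of the fibers. Pass to derived subdivisions for which $\pi$ remains simplicial. For each vertex $w$ of the subdivided $B$ and each component $\kappa$ of $\pi^{-1}(w)$, choose a real number $\eta(w,\kappa)$. Assign it to all vertices in $\kappa$, and extend linearly to a function $H:Y\to\R$. Then $H$ is constant on each component of each fiber of $\pi$. Put
\[
F=(\pi,H):Y\to B\times\R,\qquad Z=F(Y),\qquad \Gamma_z=F^{-1}(z).
\]

\begin{lemma}\label{small}
For generic $\eta$ and all $j\ge1$, we have $\dim\{z\in Z: b_1(\Gamma_z)\ge j\}\le k-j$.
\end{lemma}

\begin{proof}
The map $\pi$ is a trivial bundle over $\beta$, so the components of its fibers over $\beta$ are indexed by the components $\kappa$ of $\pi^{-1}(\hat\beta)$. Over $b\in\beta$, the value of $H$ on $\kappa$ is a positive multiple of $\eta(\hat\beta,\kappa)$ plus terms coming from proper faces of $\beta$. These values can thus be varied independently. As in Lemma \ref{gp}, for generic $\eta$ any $r$ given components have equal values only on a subset of $\beta$ of dimension at most $\dim\beta-r+1$.

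If $z$ lies over $\beta$ and $\Gamma_z$ has $r$ components, then its Euler characteristic and \eqref{ramcount} give
\[
b_1(\Gamma_z)=r+\sum_{x\in\Gamma_z}(e_G(x)-1)\le r+k-1-\dim\beta.
\]
The two bounds add up to $k$.
\end{proof}

Triangulate once more so that both maps $Y\to Z\to B$ are simplicial, with $\Ram G$ and the $\Sigma_c$ as subcomplexes. Over an open simplex $\tau$ of $Z$, the map $F$ is a trivial bundle with fiber a directed graph $\Gamma_\tau$. Lemma \ref{small} says that \eqref{count} holds.

\subsection{Choice of the slits}

On each vertical edge $a$ of $Y$, choose distinct interior points $x_{a,1},\dots,x_{a,N}$, and put
\[
P_{a,c}=(x_{a,c}*\lk a)\setminus\lk a.
\]
This set lies in the open star of $a$. The open stars of distinct vertical edges are disjoint. They also miss $\Ram G$ and the spheres $\Sigma_c$, which contain no vertical edges. Near $x_{a,c}$ the map $\pi$ is a product projection, so it sends $\lk a$ isomorphically onto the link of the vertex $\pi(a)$. Hence $P_{a,c}$ is a plaque over the open star of $\pi(a)$.

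Give the plaques $P_{a,c}$ and $\Sigma_c$ the color $c$. All these plaques are pairwise disjoint, and $F$ embeds each of them. Each meets $\Gamma_z$ in at most one point, and each edge of $\Gamma_z$ meets a plaque of every color. Which plaques meet which cycles does not change as $z$ moves in an open simplex $\tau$. So the plaques that meet $\Gamma_\tau$ can serve as its labels.

We now consider systems on $Z$ in which each piece is labelled by a plaque $P$ and lies in $F(P)$. Such a system is \emph{blocking at} $z$ if every directed cycle in $\Gamma_z$ meets the label of some piece containing $z$. We use the same terms on $Z\times I$, with the plaques $P\times I\subset Y\times I$.

\begin{lemma}\label{systems}
There is an everywhere blocking system on $Z\times I$ whose pieces are of the following three kinds.
\begin{enumerate}
\item For each color $c$, one piece labelled by $\Sigma_c$, which meets $Z\times\partial I$ in $F(\Sigma_c)\times0$ and collapses to this set.
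\item Pieces which meet $Z\times\partial I$ in a collapsible subset of $Z\times1$ and collapse to it. The colors that occur among them are exactly $1,\dots,k$.
\item Collapsible pieces disjoint from $Z\times\partial I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a system is blocking at $z\in\partial\tau$, and let $\gamma$ be a directed cycle in $\Gamma_\tau$. As $z'\in\tau$ tends to $z$, the copy of $\gamma$ in $\Gamma_{z'}$ tends to a closed directed path in $\Gamma_z$. This path is not constant, since $\theta$ has positive winding number on it. So it crosses the label $P$ of some piece containing $z$. As $P$ is a section over an open set, the nearby copies of $\gamma$ cross $P$ too.

Consequently, if a system is blocking on $\partial\tau$, then its pieces whose labels meet $\Gamma_\tau$ block all directed cycles of $\Gamma_\tau$ there, in the sense of Lemma \ref{coloring}. For these labels we have $\tau\subset F(P)$, so the pieces may be enlarged over $\tau$.

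By \eqref{count}, Lemma \ref{coloring} applies to every simplex of $Z$ with $d=k$. Induction over the skeleta, starting from the empty system, gives a blocking system on $Z$ with collapsible pieces and colors $1,\dots,k$. If one of these colors is unused, add a one-point piece of that color. Place this system on $Z\times1$.

On $Z\times0$ place the pieces $F(\Sigma_c)$, $1\le c\le N$. This system is blocking, because every directed cycle passes through some $\Sigma_c$. Now extend over the cells $\tau\times I$ in order of increasing dimension, using all $N$ colors. Lemma \ref{coloring} applies again, since
\[
\dim(\tau\times I)+b_1(\Gamma_\tau)\le k+1\le N.\qedhere
\]
\end{proof}

Lift each piece to its plaque $P\times I$, and take a small regular neighborhood there as a slit. The three kinds of pieces give, respectively, a collar of $\Sigma_c\times0$ in $\Sigma_c\times I$, a half-ball based on $Y\times1$, and an interior ball. If the neighborhoods are small enough, slits of the same color have disjoint images under $F\times\mathrm{id}$. Slits of different colors lie in disjoint plaques. So all slits are disjoint.

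Every directed cycle in a fiber of $\pi\times\mathrm{id}$ lies in a fiber of $F\times\mathrm{id}$, and hence meets a slit away from its rim. Let $u$ be a height function given by Lemma \ref{height}(1). The function $H$ is constant along the fibers and continuous across the slits. Therefore
\[
h=H+\varepsilon u
\]
is a height function for every $\varepsilon>0$. As $\varepsilon\to0$, the lens of a slit $D$ shrinks to $(F\times\mathrm{id})(D)$. So for small $\varepsilon$, lenses of the same color are disjoint. Lemma \ref{cover} now gives a mild covering of degree $N$,
\begin{equation}\label{raw}
V_1\longrightarrow S^k\times I.
\end{equation}

\subsection{Proof of Theorem \ref{reduction}}

\begin{proof}
We determine the ends of \eqref{raw} and the topology of $V_1$, and then remove the unwanted handles.

The bottom end is the covering associated with the slits $\Sigma_c\subset Y$ and some height function. There is one slit of each color, so the condition on lenses is vacuous. By Lemmas \ref{height}(2) and \ref{cover}, this end is concordant to $g$.

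The top end is associated with disc slits in $Y$ of the colors $1,\dots,k$, and it is mild by Lemma \ref{cover}. It consists of a connected covering $L_1\to S^k$ of degree $k$, and of $N-k$ copies of $S^k$, one for each remaining color.

Cutting along a slit has the same effect as deleting the interior of a regular neighborhood of it. The lens is likewise a regular neighborhood in $S^k\times I$: of an equator of $S^k\times0$, of a point of $S^k\times1$, or of an interior point, according to the kind of the slit. So $V_1$ is obtained from $Y\times I$ and $N$ copies of $S^k\times I$ by the following operations, all of which take place in the manifold part and respect orientations.
\begin{enumerate}
\item A slit of the first kind glues an equatorial band in $S^k\times0$ to a bicollar of $\Sigma_c\times0$ in $Y\times0$. Regard $S^k\times I$ as a punctured $(k+1)$-ball. Then this attaches a punctured $k$-handle along $\Sigma_c$. Read from the bottom, the result of all $N$ gluings is $L\times I$ with $N$ one-handles attached on top and $N$ open balls deleted.
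\item A slit of the second kind attaches a $1$-handle between $Y\times1$ and the boundary sphere of one of the first $k$ deleted balls. The first such handle at each sphere turns that puncture into an interior connected summand $S^1\times S^k$. The later ones are $1$-handles on the main top component.
\item A slit of the third kind adds an interior summand $S^1\times S^k$.
\end{enumerate}
Hence, relative to its bottom end,
\[
V_1\cong\bigl((L\times I)\cup\text{$1$-handles}\bigr)\,\#\,r(S^1\times S^k)\setminus(\text{$N-k$ open balls})
\]
for some $r\ge0$. Remove the $r$ summands by Corollary \ref{surgery}(2), keeping the boundary maps fixed.

Finally, $L_1\to S^k$ is connected, of dimension $k\ge3$ and degree $k\ge3$. Choose a circle in its manifold part which runs once over one of the $1$-handles and avoids the others. By Corollary \ref{surgery}(1), the covering extends mildly over a $2$-handle attached along this circle, and the new top end is again mild of degree $k$. The two handles cancel for any framing. Repeat this for every $1$-handle, and extend the $N-k$ spherical components as products. The resulting covering is mild by (M1). Its total space is $L\times I$ with $N-k$ open balls deleted, and its ends are as required.
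\end{proof}

\section{Branched coverings of $S^n$ and symmetric products}

\subsection{Proof of Theorem \ref{existence}}

\begin{lemma}\label{cone}
Let $L$ be a closed connected pseudomanifold of dimension $k\ge1$. Every mild covering $g:L\to S^k$ extends to a mild covering $cL\to D^{k+1}$.
\end{lemma}

\begin{proof}
If $\deg g\le k+1$, take the cone on $g$. Otherwise take the covering $V\to S^k\times I$ of Theorem \ref{reduction}, and cone off $S^k\times1$ and each component over it. The total space becomes $(L\times I)\cup cL\cong cL$. The covering is mild by (M1) and (M2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
We start from Alexander's covering $f:X\to S^n$. Regard $S^n$ as the double of a simplex with vertices $0,\dots,n$. Send the vertex $\hat\sigma$ of $X'$ to the vertex $\dim\sigma$, and send each $n$-simplex of $X'$ to the half of $S^n$ for which the orientation is preserved.

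Choose triangulations for which $f$ is simplicial. For a simplex $\sigma$ of codimension $c$, let $D(\sigma)$ be its dual cone. It has dimension $c$, and it is the cone on
\[
\partial D(\sigma)=\bigcup_{\tau>\sigma}D(\tau)\cong\lk\sigma.
\]
The dual cones in $S^n$ are balls. The preimage of each is a disjoint union of dual cones of $X$, and $f:D(\sigma)\to D(f\sigma)$ is a branched covering.

By induction on $c$, we replace these maps by compatible mild coverings $f':D(\sigma)\to D(f\sigma)$. For $c\le1$ they are homeomorphisms, and we keep them. Let $c\ge2$. The maps already constructed assemble to a branched covering
\[
\partial D(\sigma)\longrightarrow\partial D(f\sigma)\cong S^{c-1},
\]
which is mild by (M1). Its source is connected because $X$ is normal. Extend it over $D(\sigma)$ by Lemma \ref{cone}. After the step $c=n$ we have a branched covering $f':X\to S^n$, which is mild by (M1).
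\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
By Theorem \ref{existence} there is a mild covering $X\to S^n$ of some degree $N$. If $N>n$, Theorem \ref{reduction} with $L=X$ gives a mild covering of degree $n$. So in either case there is one of degree at most $n$. Raise its degree to $d$ by (M3), and perturb it to be simple as in Section \ref{perturb}.
\end{proof}

\subsection{Proofs of Corollaries \ref{symmetric} and \ref{witt}}

Let $f:X\to S^n$ be a covering of degree $n$ given by Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{symmetric}]
The map
\[
t:S^n\to X^{(n)},\qquad t(y)=\sum_{f(x)=y}e_f(x)\,x,
\]
is continuous by the definition of the local degree. It is injective, hence an embedding. Its preimage $W\subset X^n$ satisfies $W/S_n\cong S^n$. The last coordinate $x$ of a point of $W$ determines the unordered tuple $t(f(x))-x$ of the other coordinates, and every $x\in X$ occurs. So the last coordinate gives a continuous bijection $W/S_{n-1}\to X$ of compact Hausdorff spaces.
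\end{proof}

\begin{proof}[Proof of Corollary \ref{witt}]
Make $f$ simplicial and stratify both spaces by their skeleta. Since $f$ is finite, $f_*$ is exact and commutes with Verdier duality. Since $f$ also preserves the codimensions of strata, $f_*$ commutes with the direct images and truncations in Deligne's construction of the intersection complex \cite{GM}. Thus $f_*IC_X$ is the intersection complex of the rank $n$ permutation local system of $f$. Its self-duality is induced by the standard positive definite form.

This local system is the orthogonal sum of a constant line and a local system $\cV$ associated with the reflection representation of $S_n$. So $f_*IC_X$ is the orthogonal sum of the self-dual complexes $IC_{S^n}$ and $IC_{S^n}(\cV)$. Taking hypercohomology gives the first assertion, and $\sigma(S^n)=0$ gives the second.
\end{proof}

\begin{thebibliography}{BE2}

\bibitem[Al]{Al} J. W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920), 370--372.

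\bibitem[A]{A} M. Aligholi, \emph{$S_n$-equivariant $L$-classes of Cartesian powers of Witt spaces and the Hodge index conjecture for symmetric products}, arXiv:2611.02577.

\bibitem[B]{B} M. Banagl, \emph{Equivariant $L$-classes of Atiyah--Singer--Zagier type for singular spaces}, arXiv:2604.14913.

\bibitem[BE1]{BE1} I. Berstein and A. L. Edmonds, \emph{The degree and branch set of a branched covering}, Invent. Math. 45 (1978), 213--220.

\bibitem[BE2]{BE2} I. Berstein and A. L. Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979), 87--124.

\bibitem[Do]{Do} A. Dold, \emph{Ramified coverings, orbit projections and symmetric powers}, Math. Proc. Cambridge Philos. Soc. 99 (1986), 65--72.

\bibitem[E]{E} A. L. Edmonds, \emph{Extending a branched covering over a handle}, Pacific J. Math. 79 (1978), 363--369.

\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983), 77--129.

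\bibitem[Gr]{Gr} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. 20 (2010), 416--526.

\bibitem[Hi]{Hi} H. M. Hilden, \emph{Every closed orientable $3$-manifold is a $3$-fold branched covering space of $S^3$}, Bull. Amer. Math. Soc. 80 (1974), 1243--1244.

\bibitem[Hs]{Hs} U. Hirsch, \emph{\"Uber offene Abbildungen auf die $3$-Sph\"are}, Math. Z. 140 (1974), 203--230.

\bibitem[Hz]{Hz} F. Hirzebruch, \emph{The signature of ramified coverings}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 253--265.

\bibitem[M1]{M1} J. M. Montesinos, \emph{A representation of closed orientable $3$-manifolds as $3$-fold branched coverings of $S^3$}, Bull. Amer. Math. Soc. 80 (1974), 845--846.

\bibitem[M2]{M2} J. M. Montesinos, \emph{$4$-manifolds, $3$-fold covering spaces and ribbons}, Trans. Amer. Math. Soc. 245 (1978), 453--467.

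\bibitem[O]{O} P. A. Ostrand, \emph{Dimension of metric spaces and Hilbert's problem 13}, Bull. Amer. Math. Soc. 71 (1965), 619--622.

\bibitem[P]{P} R. Piergallini, \emph{Four-manifolds as $4$-fold branched covers of $S^4$}, Topology 34 (1995), 497--508.

\bibitem[RS]{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Si]{Si} P. H. Siegel, \emph{Witt spaces: a geometric cycle theory for $KO$-homology at odd primes}, Amer. J. Math. 105 (1983), 1067--1105.

\bibitem[Sm]{Sm} L. Smith, \emph{Transfer and ramified coverings}, Math. Proc. Cambridge Philos. Soc. 93 (1983), 485--493.

\bibitem[Z]{Z} D. Zagier, \emph{Equivariant Pontrjagin classes and applications to orbit spaces}, Lecture Notes in Math. 290, Springer, 1972.

\end{thebibliography}

\end{document}
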